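\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{dfn*}{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{On the Equivalence of $L_1$ and Euclidean Distortion for Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a flat torus which embeds into $L_1$ with distortion $D$ embeds into Hilbert space
with distortion $CD$, where $C$ depends neither on the lattice nor on the dimension. For the
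quotient of a normed space by a lattice, $C$ is multiplied by the type 2 constant of the norm.
The underlying analytic fact is that on a flat torus, every translation-invariant Poincar\'e
inequality in $L_2$ implies its isoperimetric counterpart in $L_1$, with a universal loss in the
constant. The proof approximates a set by Lipschitz graphs in Gaussian random directions, and
absorbs the errors into the inequality being proved.
\end{abstract}

\section{Introduction}

Let $\Lambda$ denote a lattice of full rank in a normed space $X=(\R^n,\norm{\cdot})$, and equip
$T=X/\Lambda$ with the quotient metric. We write $\norm{g}_T$ for the distance from $g\in T$ to
$0$. The case of main interest is that of a Euclidean norm, when $T$ is called a \emph{flat torus}.
Although a flat torus is locally Euclidean, its global geometry may be far from that of any subset
of Hilbert space. We compare two standard ways of quantifying this.

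\subsection{The Two Distortions}

\begin{dfn*}
The $L_p$ distortion $c_p(M)$ of a metric space $(M,d)$ is the infimum of those $D$ for which some
$\Theta:M\to L_p$ satisfies
\[
d(x,y)/D\le\norm{\Theta(x)-\Theta(y)}_p\le d(x,y)\qquad\forall x,y\in M .
\]
\end{dfn*}

Hilbert space is isometric to a subspace of $L_1$, so $c_1\le c_2$. The two parameters are of
different natures. The Euclidean distortion $c_2$ is governed by quadratic inequalities, whereas
$c_1$ is governed by cuts, and hence by isoperimetric inequalities \cite{LLR}. Their study on flat
tori began with the following result \cite{KN}.

\begin{thm}[Khot--Naor]
In every dimension $n$ there is a flat torus with $c_1(T)\ge c\sqrt n$.
\end{thm}

Throughout, $c,C$ denote positive universal constants, whose values may change from line to line,
and $A\simeq B$ stands for $cB\le A\le CB$. In the other direction, Haviv and Regev \cite{HR}
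showed that $c_2(T)\le Cn\sqrt{\log n}$, and this was improved in \cite{ART}.

\begin{thm}[Agarwal--Regev--Tang]\label{thm:ART}
Every flat torus of dimension $n\ge2$ satisfies $c_2(T)\le C\sqrt{n\log n}$.
\end{thm}

\subsection{Comparing the Distortions}

These theorems concern the worst lattice. For an individual lattice, Heimendahl, L\"ucke, Vallentin
and Zimmermann \cite{HLVZ} expressed $c_2(T)$ as the value of a semidefinite program over the dual
lattice. Can $c_1(T)$ be of smaller order? To the best of our knowledge this has remained open
since \cite{KN}, the only general bound on $c_2(T)/c_1(T)$ in the literature being the one given by
Theorem \ref{thm:ART}.

A comparison cannot follow from homogeneity alone. The Hamming cube $\{0,1\}^n$ has $c_1=1$ and
$c_2=\sqrt n$ (Enflo \cite{En}). More delicately, Naor and Young \cite{NY2} proved that large balls
of radius $r$ in the three-dimensional discrete Heisenberg group have $c_1\simeq(\log r)^{1/4}$,
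while $c_2\simeq(\log r)^{1/2}$.

\subsection{Main Theorem}

Let $T_2(X)$ be the least constant such that
$\E\norm{\sum\gamma_ix_i}^2\le T_2(X)^2\sum\norm{x_i}^2$ for all finite families $x_i\in X$, where
the $\gamma_i$ are independent standard Gaussians. It equals $1$ for a Euclidean norm.

\begin{thm}\label{thm:main}
Every flat torus satisfies $c_1(T)\simeq c_2(T)$. More generally, for every finite-dimensional
normed space $X$ and every lattice $\Lambda\subset X$,
\[
c_1(X/\Lambda)\le c_2(X/\Lambda)\le C\,T_2(X)\,c_1(X/\Lambda).
\]
\end{thm}

This may be viewed as a non-linear version, for subsets of $L_1$, of Kwapie\'n's theorem \cite{Kw}
that a space of type 2 and cotype 2 is Hilbertian. We deduce it from the following equivalence.
Norms of functions on $T$ are taken with respect to the Haar probability measure, and
$\Delta_gf:=f(\cdot+g)-f$.

\begin{thm}\label{thm:transfer}
Let $T$ be a flat torus and $\mu$ a finite Borel measure on $T$. If
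\begin{equation}\label{eq:L2}
\int_T\norm{\Delta_gf}_2^2\,d\mu(g)\le\norm{\nabla f}_2^2\qquad\forall f\in H^1(T),
\end{equation}
then
\begin{equation}\label{eq:L1}
\int_T\norm{\Delta_gf}_1^2\,d\mu(g)\le C\norm{\nabla f}_1^2\qquad\forall f\in W^{1,1}(T).
\end{equation}
Conversely, \eqref{eq:L1} with constant $1$ implies \eqref{eq:L2}.
\end{thm}

When $\mu$ is a multiple of the Haar measure, this gives Buser's inequality \cite{Bu} for $T$.
Ledoux's proof of that inequality \cite{Le} runs the heat flow for one suitably chosen time. A
general $\mu$ involves arbitrarily many scales, and the difficulty is to avoid paying for each of
them.

\subsection{Ingredients of the Proof}

Naor and Young \cite{NY1} proved an inequality of the form \eqref{eq:L1} in Heisenberg groups of
dimension at least five. They reduce it to Lipschitz graphs, to which an $L_2$ inequality applies.
We follow this plan. Their reduction is a corona decomposition, whose constants depend on the
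dimension, and we replace it by two steps.

First, we divide the scales into $O(1/\varepsilon)$ blocks, on each of which a given set is nearly
monotone along lines. Such use of monotonicity is due to Cheeger, Kleiner and Naor \cite{CKN}. The
structure below a block is removed by a lemma of Neeman \cite{Ne}. Within a block, we express the
set through Lipschitz graphs in Gaussian directions, up to an error whose total variation is an
$O(\varepsilon)$ fraction of the perimeter. This requires a dimension-free Lipschitz truncation,
which we derive from Klartag's needle decomposition \cite{Kl}.

Second, we strengthen \eqref{eq:L1} to a maximal inequality in $L_{3/2}(\mu)$, and apply that
inequality, with its unknown best constant, to the errors. Together they contribute only an
$O(\varepsilon^{1/3})$ fraction of that constant, and can be absorbed.

Section \ref{sec:poincare} reduces Theorem \ref{thm:main} to Theorem \ref{thm:transfer}. Section
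\ref{sec:scales} proves the latter, given an estimate on a single block which is established in
Section \ref{sec:graph}. Section \ref{sec:cons} collects some consequences, and the Appendix
contains the truncation lemma.

\section{Translation-Invariant Poincar\'e Inequalities}\label{sec:poincare}

The characters of $T$ are $e^{i\ip\xi x}$, for $\xi\in\widehat T:=2\pi\Lambda^*$. Put
\[
\psi_\mu(\xi):=\int_T|e^{i\ip\xi g}-1|^2\,d\mu(g).
\]
By Parseval's identity, \eqref{eq:L2} says that $\psi_\mu(\xi)\le|\xi|^2$ on $\widehat T$. The
converse assertion of Theorem \ref{thm:transfer} therefore follows by testing on $\cos\ip\xi x$.

\begin{dfn*}
Let $\mathcal G$ be the convex hull of $\{x\otimes x:\norm x\le1\}$. We denote by $\mathcal D(T)^2$
the supremum of $\int\norm g_T^2\,d\mu$ over all finitely supported $\mu$ for which some
$\Gamma\in\mathcal G$ satisfies
\begin{equation}\label{eq:cert}
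\psi_\mu(\xi)\le\ip{\Gamma\xi}\xi\qquad\forall\xi\in\widehat T.
\end{equation}
\end{dfn*}

The next lemma is the usual duality for Euclidean distortion (cf.\ \cite{LLR,HLVZ}).

\begin{lem}\label{lem:dual}
$c_2(T)\le\mathcal D(T)$.
\end{lem}

\begin{proof}
Let $0<D<c_2(T)$. Some finite subset of $T$ has Euclidean distortion greater than $D$. Let $G$ be
the set of its non-zero differences. Call a finitely supported $\tau:\widehat T\to\R_+$ admissible
if $\sum\tau_\xi\ip\xi x^2\le\norm x^2$ for all $x$. In that case the map
$x\mapsto(\sqrt{\tau_\xi}\,e^{i\ip\xi x})_\xi$ is $1$-Lipschitz on $T$. Hence
$(\norm g_T^2/D^2)_{g\in G}$ is not in the closure of the convex set
\[
\Big\{z\in\R^G:\ \text{for some admissible }\tau,\ \
z_g\le\sum_\xi\tau_\xi|e^{i\ip\xi g}-1|^2\ \ \forall g\in G\Big\}.
\]
Separation yields $\mu\ge0$ on $G$ with $\int\norm g_T^2\,d\mu>D^2$ and
$\sum\tau_\xi\psi_\mu(\xi)\le1$ for all admissible $\tau$. By homogeneity,
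$\sum\tau_\xi\psi_\mu(\xi)\le\max_{\Gamma\in\mathcal G}\sum\tau_\xi\ip{\Gamma\xi}\xi$ for all
finitely supported $\tau\ge0$. As $\mathcal G$ is compact and convex, the minimax theorem provides
$\Gamma$ satisfying \eqref{eq:cert}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to show that $\mathcal D(T)\le CT_2(X)c_1(T)$. Let $\mu,\Gamma$ satisfy \eqref{eq:cert},
and let $Y$ be a centered Gaussian vector with covariance $\Gamma$. Since
$\Gamma=\sum x_i\otimes x_i$ with $\sum\norm{x_i}^2\le1$, we have $\E\norm Y\le T_2(X)$. Apply
Theorem \ref{thm:transfer} in the Euclidean structure whose dual quadratic form is
$\Gamma+\delta\,\mathrm{Id}$, and let $\delta\to0$. For smooth $f$ this gives
\[
\Big(\int\norm{\Delta_gf}_1^2\,d\mu\Big)^{1/2}
\le C\int_T\ip{\Gamma\,df}{df}^{1/2}\le C\,\E\norm{\partial_Yf}_1 .
\]
Let $\Theta:T\to L_1(\Omega)$ be $1$-Lipschitz, and write $\Theta_\omega(x)=\Theta(x)(\omega)$. If
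the $\Theta_\omega$ are smooth, Minkowski's inequality yields
\[
\Big(\int\Big(\int_T\norm{\Delta_g\Theta(x)}_{L_1(\Omega)}\,dx\Big)^2d\mu(g)\Big)^{1/2}
\le C\,\E\int_\Omega\norm{\partial_Y\Theta_\omega}_1\,d\omega\le C\,\E\norm Y .
\]
The outer inequality extends to every $1$-Lipschitz $\Theta$ by mollification. If $\Theta$ has
distortion $D$, its left-hand side is at least $D^{-1}(\int\norm g_T^2\,d\mu)^{1/2}$.
\end{proof}

\section{The Multi-Scale Argument}\label{sec:scales}

From now on $T$ is a flat torus and $\mu$ satisfies \eqref{eq:L2}. Multiplying by a circle if
necessary, we assume $n\ge2$. We write $|E|$ for the Haar measure of $E$, $\TV(f)=\int|Df|$ and
$\Per(E)=\TV(1_E)$. Surface measure $dS$ is normalized accordingly.

Let $v$ be a standard Gaussian vector in $\R^n$, and set $H_sf(x):=\E f(x+sv)$. Let $\Phi$ be the
standard normal distribution function, and $I:=\Phi'\circ\Phi^{-1}$. We use three standard
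estimates:
\begin{align}
\norm{f-H_sf}_1\le\E\norm{\Delta_{sv}f}_1&\le\sqrt{2/\pi}\;s\,\TV(f),\label{eq:H1}\\
|\nabla H_sf|&\le I(H_sf)/s\le1/s\qquad(0\le f\le1),\label{eq:H2}\\
\norm{\nabla H_sf}_2&\le\norm{H_{s/2}f}_2/s.\label{eq:H3}
\end{align}
The first follows by integrating along segments. The second is the flat case of an estimate of
Bakry and Ledoux \cite{BL}. It follows from $s\nabla H_sf(x)=\E[vf(x+sv)]$, since among functions
with a given mean, a component of this expectation is maximized by the indicator of a half-space.
The third is a comparison of Fourier multipliers.

\subsection{A Maximal Inequality}

Define
\[
N_f(g):=\sup_{s\in2^{\mathbb Z}}s^{1/3}\norm{H_s\Delta_gf}_2^2,
\]
and let $K$ be the least constant such that $\norm{N_{1_E}}_{L_{3/2}(\mu)}\le K\Per(E)$ for all sets
$E$ of finite perimeter. Then $K<\infty$. Indeed, $\mu$ is finite, and if $\lambda_1$ is the
spectral gap of $T$, then
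\[
\norm{H_s\Delta_g1_E}_2^2\le e^{-\lambda_1s^2}\norm{\Delta_g1_E}_1
\le e^{-\lambda_1s^2}\norm g_T\Per(E).
\]
Writing a bounded function as an integral of indicators of its level sets, and using
Cauchy--Schwarz and the co-area formula, we obtain
\begin{equation}\label{eq:Kf}
\norm{N_f}_{L_{3/2}(\mu)}\le2K\norm f_\infty\TV(f).
\end{equation}

\begin{thm}\label{thm:K}
$K\le C$.
\end{thm}

Fix a set $E$ with $0<P:=\Per(E)<\infty$, and put $Q_g(s):=\norm{H_s\Delta_g1_E}_2^2$. This is
non-increasing in $s$. For $u=\Delta_g1_E$ we have $Q_g(0)-Q_g(s)=\ip u{u-H_{\sqrt2s}u}$, so
\eqref{eq:H1} gives
\begin{equation}\label{eq:Q0}
\norm{\Delta_g1_E}_1=Q_g(0)\le Q_g(s)+3sP .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:transfer}, given Theorem \ref{thm:K}]
Insert $Q_g(s)\le s^{-1/3}N_{1_E}(g)$ in \eqref{eq:Q0} and optimize over dyadic $s$. This gives
$\norm{\Delta_g1_E}_1^2\le CN_{1_E}(g)^{3/2}P^{1/2}$, whose integral is at most $CP^2$. The
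co-area formula and Minkowski's inequality extend the conclusion from sets to functions.
\end{proof}

\subsection{Blocks of Scales}

The perimeter of $E$ which is visible at scale $r$ is measured by
\[
W_E(r):=\sqrt{\pi/2}\;\frac{\E\norm{\Delta_{rv}1_E}_1}{r}.
\]
By the triangle inequality and \eqref{eq:H1}, $W_E(2r)\le W_E(r)\le P$. We include the short proof
of the following lemma from \cite{Ne}.

\begin{lem}[Neeman]\label{lem:Neeman}
For every $\varepsilon>0$ there is $\eta>0$, depending only on $\varepsilon$, with the following
property. For every $a>0$ there is an open set $F$ with smooth boundary such that
\[
\Per(F)\le(1+\varepsilon)W_E(a),\qquad|E\triangle F|\le aP/\eta .
\]
\end{lem}

\begin{proof}
Let $f=H_a1_E$ and $w(t)=\min(t,1-t)/I(t)$, so that $\int_0^1w=\sqrt{2/\pi}$. By the co-area
formula and \eqref{eq:H2},
\[
\int_0^1w(t)\Per\{f>t\}\,dt\le\frac1a\int\min(f,1-f)\le\frac{\norm{1_E-f}_1}a
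=\sqrt{2/\pi}\,W_E(a).
\]
Choose $\eta$ so that $(1+\varepsilon)\int_\eta^{1-\eta}w\ge\sqrt{2/\pi}$. By Sard's theorem, the
first assertion holds for $F=\{f>t\}$ with some regular value $t\in[\eta,1-\eta]$. The second
follows because $|1_E-f|\ge\eta$ on $E\triangle F$.
\end{proof}

The estimate on a single block reads as follows. It is proved in Section \ref{sec:graph}.

\begin{prop}\label{prop:block}
Let $0<\varepsilon\le1/100$ and $b,P>0$. Let $F$ be an open set with smooth boundary such that
\[
\Per(F)\le2P,\qquad\Per(F)-W_F(b)\le3\varepsilon P .
\]
Then there are $M,B:T\to\R_+$ with $\norm M_{L_{3/2}(\mu)}\le C\varepsilon KP$ and
$\int B\,d\mu\le CP/\varepsilon$, such that for all $g$ and all dyadic $s\le\varepsilon b/4$,
\[
\norm{H_s\Delta_g1_F}_2^2\le s^{-1/3}M(g)+s^{-1}B(g).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:K}]
Fix $\varepsilon\le1/100$, and let $C_\varepsilon$ denote constants depending only on
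$\varepsilon$. We claim that there are $\overline M,\overline B$ such that
\begin{gather}
Q_g(s)\le s^{-1/3}\overline M(g)+s^{-1}\overline B(g)\qquad\forall s\in2^{\mathbb Z},
\label{eq:all}\\
\norm{\overline M}_{L_{3/2}(\mu)}\le C\varepsilon^{1/3}KP,\qquad
\int\overline B\,d\mu\le C_\varepsilon P .\label{eq:all2}
\end{gather}
Since $sQ_g(s)\le se^{-\lambda_1s^2}$, all scales outside a finite range are accounted for by
including in $\overline B$ a positive constant of integral at most $P$. Divide that range into at
most $2/\varepsilon$ blocks of consecutive dyadic scales, according to the value of
$\lfloor W_E(s)/(\varepsilon P)\rfloor$. Call a block with least element $a$ and greatest element
$b$ \emph{long} if $b\ge3a/(\varepsilon\eta)$.

For a long block take $F$ from Lemma \ref{lem:Neeman}. Then $\Per(F)\le2P$ and
\[
W_F(b)\ge W_E(b)-3|E\triangle F|/b\ge W_E(a)-2\varepsilon P\ge\Per(F)-3\varepsilon P,
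\]
so Proposition \ref{prop:block} supplies functions $M,B$. Put $J=1_E-1_F$, and add to $\overline B$
the function
\[
2B(g)+2\sum_{s\in2^{\mathbb Z},\,s\ge a}s\norm{H_s\Delta_gJ}_2^2 .
\]
By \eqref{eq:L2} and \eqref{eq:H3}, its integral is at most
$CP/\varepsilon+4\norm J_2^2/a\le C_\varepsilon P$. Let $\overline M$ be the maximum of the
functions $2M$ over all long blocks (and $0$ if there are none). Then
\[
\norm{\overline M}_{L_{3/2}(\mu)}\le(2/\varepsilon)^{2/3}\,C\varepsilon KP,
\]
and \eqref{eq:all} holds for $a\le s\le\varepsilon b/4$ in every long block.

At most $C_\varepsilon$ scales remain. For each of them add $sQ_g(s)$ to $\overline B$. By
\eqref{eq:L2} and \eqref{eq:H2}, this has integral at most $s\norm{\nabla H_s1_E}_2^2\le P$. The
claim is proved.

Now fix $g$, and choose a dyadic $s_*$ within a factor $2$ of $(\overline B(g)/P)^{1/2}$. For
$s\ge s_*$ use \eqref{eq:all} at $s$. For $s<s_*$ use $Q_g(s)\le Q_g(s_*)+3s_*P$, which follows
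from \eqref{eq:Q0}, together with \eqref{eq:all} at $s_*$. We obtain
\[
N_{1_E}\le\overline M+C\,\overline B^{2/3}P^{1/3}.
\]
Taking norms and using \eqref{eq:all2}, and then taking the supremum over $E$, gives
$K\le C\varepsilon^{1/3}K+C_\varepsilon$. Since $K<\infty$, a small universal choice of
$\varepsilon$ completes the proof.
\end{proof}

\section{The Graph Approximation Argument}\label{sec:graph}

We now prove Proposition \ref{prop:block}. Set $\rho=b/4$ and $R=\varepsilon\rho$, and let $\nu$ be
the inner unit normal of $F$, so that $D1_F=\nu\,dS$. We repeatedly use the area formula for the map
$(x,\tau)\mapsto x+\tau w$ on $\partial F\times\R$, whose Jacobian is $|\ip\nu w|$. All constants in
this section are independent of $\varepsilon$.

\subsection{Most Lines Cross Once}

For $x\in\partial F$, call $(x,w)$ \emph{simple} if $x+\tau w\notin\partial F$ whenever
$0<|\tau|\le b/2$. With $w$ a standard Gaussian vector, put
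\[
e(x):=\E\big[\,|\ip{\nu(x)}w|\,1_{\{(x,w)\text{ is not simple}\}}\big].
\]

\begin{lem}\label{lem:e}
$\int_{\partial F}e\,dS\le12\varepsilon P$.
\end{lem}

\begin{proof}
Fix $w$, and let $k(y)$ be the number of $\tau\in(0,b)$ with $y+\tau w\in\partial F$. Almost
everywhere,
\[
|\Delta_{bw}1_F|\le\min(1,k)\le k-\tfrac12k1_{\{k\ge2\}}.
\]
If $(x,w)$ is not simple, then $k(x-\tau w)\ge2$ for a set of $\tau\in(0,b)$ of length at least
$b/2$. The area formula therefore gives
\[
\norm{\Delta_{bw}1_F}_1\le b\int_{\partial F}|\ip\nu w|\,dS
-\frac b4\int_{\partial F}|\ip\nu w|\,1_{\{(x,w)\text{ is not simple}\}}\,dS .
\]
Take expectations and use the assumption on $W_F(b)$.
\end{proof}

Lines which are nearly tangent to $\partial F$ must be discarded. We detect them by the smooth
function
\[
\kappa_v(x):=\int_0^1H_\rho1_F(x+t\rho v)\,dt .
\]
It satisfies
\begin{equation}\label{eq:kappa}
|\nabla\kappa_v|\le1/\rho,\qquad\norm{\nabla\kappa_v}_1\le2P,\qquad
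|\kappa_v(x+\tau v)-\kappa_v(x)|\le0.01\quad(|\tau|\le R).
\end{equation}
The last bound holds because the window of integration is shifted by at most $\varepsilon$. Let
$\Psi(a):=\int_0^1\Phi(ta)\,dt$. This is an increasing bijection from $\R$ onto $(0,1)$, with
$\Psi(0)=1/2$.

\begin{lem}\label{lem:kappa}
For every $x\in\partial F$, $\;\Prob\big(|\kappa_v(x)-\Psi(\ip\nu v)|>0.02\big)\le Ce(x)$.
\end{lem}

\begin{proof}
Let $v'$ be standard Gaussian and $t$ uniform on $[0,1]$, with $v,v',t$ independent. Then
$w=(tv+v')/\sqrt{1+t^2}$ is standard Gaussian, and
\[
\kappa_v(x)=\Prob\big(x+\rho\sqrt{1+t^2}\,w\in F\mid v\big),\qquad
\Psi(\ip\nu v)=\Prob\big(\ip\nu w>0\mid v\big).
\]
The two events agree almost surely when $(x,w)$ is simple. The conditional density of $\ip\nu w$ is
at most $1$. Hence, for any $\delta>0$,
\[
|\kappa_v(x)-\Psi(\ip\nu v)|\le2\delta
+\delta^{-1}\E\big[\,|\ip\nu w|\,1_{\{(x,w)\text{ is not simple}\}}\mid v\big].
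\]
Take $\delta=1/200$ and apply Markov's inequality.
\end{proof}

Put $a_0=\Psi^{-1}(0.55)>0$. Given $v$, call $x\in\partial F$ \emph{good} if $(x,v)$ is simple and
$\ip\nu v\ge a_0$. Call it \emph{exceptional} if it is not good and $\kappa_v(x)\ge0.58$. Let
$\alpha_v$ be the surface measure of the exceptional set. At an exceptional point, either the event
of Lemma \ref{lem:kappa} occurs, or $\ip\nu v\ge a_0$ and $(x,v)$ is not simple. Thus
\begin{equation}\label{eq:alpha}
\E\alpha_v\le C\int_{\partial F} e\,dS\le C\varepsilon P .
\end{equation}

Let $\theta$ vanish below $0.8$, equal $1$ above $0.9$, and be affine in between. Put
$\theta_v=\theta(\kappa_v)$ and $\bar\theta=\E\theta_v$. Let $c_0=\frac12\Prob(\Psi(\gamma)\ge0.92)$,
with $\gamma$ a standard Gaussian variable. We define a partition of unity by
\[
\chi_v:=\frac{\theta_v}{\max(\bar\theta,c_0)},\qquad
\chi_*:=1-\E\chi_v=(1-\bar\theta/c_0)_+ .
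\]
By \eqref{eq:kappa}, each of these functions $\chi$ satisfies
\begin{equation}\label{eq:chi}
0\le\chi\le C,\qquad|\nabla\chi|\le C/\rho,\qquad\norm{\nabla\chi}_1\le CP .
\end{equation}
Lemma \ref{lem:kappa} gives $\bar\theta\ge2c_0-Ce$ on $\partial F$. Consequently
\begin{equation}\label{eq:chistar}
\int_{\partial F}\chi_*\,dS\le C\varepsilon P .
\end{equation}

\subsection{Construction of the Graphs}

The following lemma is proved in the Appendix. We write $DU=\nabla U\,dx+D^sU$ for the Lebesgue
decomposition of the derivative.

\begin{lem}\label{lem:trunc}
Let $U\in BV(T)$ and $L>0$, and put $\mathcal E=\int(|\nabla U|-L)_++|D^sU|(T)$. There is a
$4L$-Lipschitz function $\varphi$ with $|\{U\ne\varphi\}|\le\mathcal E/L$. In particular,
\[
\TV(U-\varphi)\le\int_{\{U\ne\varphi\}}(|\nabla U|+|\nabla\varphi|)+|D^sU|(T)\le6\mathcal E .
\]
\end{lem}

Apply it first to $\chi_*1_F$ with $L=C/\rho$, and truncate the resulting function to $[0,1]$. By
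\eqref{eq:chi} and \eqref{eq:chistar}, we obtain
\begin{equation}\label{eq:star}
\chi_*1_F=\varphi_*+h_*,\qquad\norm{\nabla\varphi_*}_2^2\le CP/\rho,\qquad|h_*|\le1,\qquad
\TV(h_*)\le C\varepsilon P .
\end{equation}

\begin{lem}\label{lem:graph}
For almost every $v$ there is a Lipschitz function $\varphi_v$ with
$\norm{\nabla\varphi_v}_2^2\le CRP$, such that the functions
\[
f_v(x):=\frac1{2R}\int_{-R}^R1_{\{\varphi_v(x+\sigma v)>\sigma\}}\,d\sigma,\qquad
h_v:=\chi_v(1_F-f_v)
\]
satisfy $\E\,\TV(h_v)\le C\varepsilon P$.
\end{lem}

\begin{proof}
For almost every $v$ we have $\ip\nu v\ne0$ almost everywhere on $\partial F$. For such $v$ the
function
\[
U(y):=\int_{-R}^R\big(1_F(y+\tau v)-\tfrac12\big)\,d\tau
\]
belongs to $W^{1,1}$, and
\[
\nabla U(y)=\sum_{|\tau|<R,\ y+\tau v\in\partial F}\frac{\nu}{|\ip\nu v|}(y+\tau v).
\]
We call the points in this sum the \emph{crossings} of $y$. A good crossing of $y$ is its only
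crossing.

Let $\zeta$ vanish below $0.6$, equal $1$ above $0.7$, and be affine in between. Put
$V=\zeta(\kappa_v)U$. If $\kappa_v(y)>0.6$, then by \eqref{eq:kappa} each crossing of $y$ is either
good or exceptional. Since $|U|\le R$, it follows that
\[
|\nabla V|\le1+\frac1{a_0}+\Xi,\qquad
\Xi(y):=\sum_{\text{exceptional crossings of }y}\frac1{|\ip\nu v|},\qquad
\int\Xi=2R\alpha_v .
\]
Also $\norm{\nabla V}_1\le CRP$. Lemma \ref{lem:trunc} gives a $C$-Lipschitz function
$\varphi=\varphi_v$, which we may select measurably in $v$, with
\begin{equation}\label{eq:contact}
|\{V\ne\varphi\}|+\int_{\{V\ne\varphi\}}(|\nabla V|+|\nabla\varphi|)\le CR\alpha_v .
\end{equation}
As $\alpha_v\le2P$, we get $\norm{\nabla\varphi}_2^2\le C\norm{\nabla\varphi}_1\le CRP$.

We next compare $D1_F$ with $Df_v$. Let $Z$ be a continuous vector field with $|Z|\le\theta_v$. For
$q\in W^{1,1}$ put
\[
G_q(y):=\ip{\nabla q(y)}{Z(y-q(y)v)}\,1_{\{|q(y)|<R\}} .
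\]
The co-area formula gives $\int\ip Z{Df_v}=\frac1{2R}\int G_\varphi$. By \eqref{eq:kappa}, $G_q$
vanishes unless $\kappa_v>0.79$, and so $G_V=G_U$. Hence \eqref{eq:contact} implies that
$\int|G_\varphi-G_U|\le CR\alpha_v$.

The map $(x,\sigma)\mapsto x+\sigma v$ is injective on $\{x\text{ good}\}\times(-R,R)$. On its image
$\mathcal T$ we have $U=\sigma$ and $\nabla U=\nu/\ip\nu v$. Therefore
\[
\frac1{2R}\int_{\mathcal T}G_U=\int_{\text{good}}\ip Z\nu\,dS .
\]
Outside $\mathcal T$ we have $|G_U|\le\Xi$. Moreover, any point of $\partial F$ which is not good
and at which $Z\ne0$ is exceptional. Combining these observations and taking the supremum over $Z$,
\begin{equation}\label{eq:TVerr}
\int\theta_v\,|D(1_F-f_v)|\le C\alpha_v .
\end{equation}

Finally, suppose that $\kappa_v(x)\ge0.8$ and that $x+[-2R,2R]v$ misses $\partial F$. For
$|\sigma|<R$ we then have $V(x+\sigma v)=\pm R$ and $1_{\{V(x+\sigma v)>\sigma\}}=1_F(x)$. Thus
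\[
\int_{\{\kappa_v\ge0.8\}}|1_F-f_v|\le4R\int_{\partial F}|\ip\nu v|\,dS+|\{V\ne\varphi\}|,
\]
and the right-hand side has expectation at most $CRP$. Since $\nabla\chi_v$ vanishes where
$\kappa_v<0.8$, the product rule together with \eqref{eq:alpha}, \eqref{eq:chi} and
\eqref{eq:TVerr} gives
\[
\E\,\TV(h_v)\le C\,\E\alpha_v+CRP/\rho\le C\varepsilon P .\qedhere
\]
\end{proof}

After a short averaging in the direction $v$, differences of $f_v$ are controlled quadratically by
those of $\varphi_v$. This is what allows us to use \eqref{eq:L2}.

\begin{lem}\label{lem:avg}
Let $0<\ell\le R$ and $A_vf(x):=\frac1{2\ell}\int_{-\ell}^\ell f(x+\tau v)\,d\tau$. Then
\[
\big\Vert A_v|\Delta_gf_v|\big\Vert_2^2\le\frac{\norm{\Delta_g\varphi_v}_2^2}{2\ell R}.
\]
\end{lem}

\begin{proof}
Let $m(y,t)$ be the length of the intersection of $[t-\ell,t+\ell]$ with the interval between
$\varphi_v(y)$ and $\varphi_v(y+g)$. Substituting $t=\sigma+\tau$ gives
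\[
A_v|\Delta_gf_v|(x)\le\frac1{4\ell R}\int_{-2R}^{2R}m(x+tv,t)\,dt .
\]
Apply Cauchy--Schwarz, integrate in $x$, and use
$\int_\R m(y,t)^2\,dt\le2\ell|\Delta_g\varphi_v(y)|^2$.
\end{proof}

\subsection{Conclusion of the Proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
Fix $g$ and a dyadic $s\le R$. Put $u=\Delta_g1_F$ and $\ell=\varepsilon s$. The operator $A_v$ is a
self-adjoint contraction which commutes with $H_s$. Since $\chi_*+\E\chi_v=1$,
\begin{align*}
\norm{H_su}_2^2={}&\ip{H_su}{H_s(\chi_*u)}+\E\ip{H_su}{A_vH_s(\chi_vu)}\\
&+\E\ip{(1-A_v)H_su}{H_s(\chi_vu)} .
\end{align*}
The function $u$ does not depend on $v$, so by \eqref{eq:H3},
\[
\E\norm{(1-A_v)H_su}_2^2\le\ell^2\,\E\norm{\partial_vH_su}_2^2
=\ell^2\norm{\nabla H_su}_2^2\le\varepsilon^2\norm{H_{s/2}u}_2^2 .
\]
Cauchy--Schwarz now yields
\begin{equation}\label{eq:split}
\begin{split}
\norm{H_su}_2^2\le C\Big(&\norm{H_s(\chi_*u)}_2^2+\E\norm{A_vH_s(\chi_vu)}_2^2\\
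&+\varepsilon\norm{H_{s/2}u}_2^2+\varepsilon\,\E\norm{H_s(\chi_vu)}_2^2\Big).
\end{split}
\end{equation}
For $|f|\le1$ we have $|\chi\Delta_gf-\Delta_g(\chi f)|\le|\Delta_g\chi|$. Applying this to $1_F$
and to $1_F-f_v$, we get
\begin{align*}
\norm{H_s(\chi_*u)}_2&\le\norm{H_s\Delta_gh_*}_2+\norm{\Delta_g\varphi_*}_2
+\norm{\Delta_g\chi_*}_2,\\
\norm{A_vH_s(\chi_vu)}_2&\le\norm{H_s\Delta_gh_v}_2+C\big\Vert A_v|\Delta_gf_v|\big\Vert_2
+\norm{\Delta_g\chi_v}_2,\\
\norm{H_s(\chi_vu)}_2&\le\norm{H_s\Delta_g(\chi_v1_F)}_2+\norm{\Delta_g\chi_v}_2 .
\end{align*}
Insert these in \eqref{eq:split}, and use Lemma \ref{lem:avg} and $1\le R/s$. The asserted
inequality follows, with
\begin{align*}
M&=C\big(N_{h_*}+\E N_{h_v}+\varepsilon N_{1_F}+\varepsilon\,\E N_{\chi_v1_F}\big),\\
B(g)&=\frac C{\varepsilon R}\,\E\norm{\Delta_g\varphi_v}_2^2
+CR\big(\norm{\Delta_g\varphi_*}_2^2+\norm{\Delta_g\chi_*}_2^2+\E\norm{\Delta_g\chi_v}_2^2\big).
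\end{align*}
Neither function depends on $s$. By \eqref{eq:Kf}, \eqref{eq:star}, Lemma \ref{lem:graph} and the
bound $\TV(\chi_v1_F)\le CP$, we have $\norm M_{L_{3/2}(\mu)}\le C\varepsilon KP$. By \eqref{eq:L2}
and the gradient bounds in \eqref{eq:chi}, \eqref{eq:star} and Lemma \ref{lem:graph},
\[
\int B\,d\mu\le CP/\varepsilon+CRP/\rho\le CP/\varepsilon .\qedhere
\]
\end{proof}

\section{Consequences and Optimality}\label{sec:cons}

For $1\le p\le2$, $L_2$ embeds isometrically into $L_p$, and $L_p$ into $L_1$. Together with Section
\ref{sec:poincare}, this determines all of the corresponding distortions from the dual lattice.

\begin{cor}
For every flat torus and every $1\le p\le2$,
\[
c_p(T)^2\simeq\sup\frac{\int\norm g_T^2\,d\mu}{\operatorname{tr}\Gamma},
\]
where the supremum is over finitely supported $\mu$ and non-zero positive semidefinite $\Gamma$
satisfying \eqref{eq:cert}.
\end{cor}

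In particular, the semidefinite program of \cite{HLVZ} determines $c_1(T)$ up to a universal factor,
and every lower bound on the Euclidean distortion of a flat torus holds for $L_1$ as well.

\begin{rem}
The dependence on $T_2(X)$ in Theorem \ref{thm:main} has the correct order. Take $X=\ell_1^n$ and
$\Lambda=\mathbb Z^n$. A circle embeds isometrically into $L_1$, so $c_1(X/\Lambda)=1$. On the other
hand $X/\Lambda$ contains the Hamming cube $\{0,1/2\}^n$, so $c_2(X/\Lambda)\ge\sqrt n\ge T_2(X)$.
\end{rem}

\section*{Appendix: Lipschitz Truncation}

The classical Lipschitz truncation \cite{AF} relies on the maximal function, and its constants
depend on the dimension. For dimension-free results of this type on Gaussian spaces, see
\cite{ABT,Sh}. We derive the version we need from the flat case of the needle decomposition
\cite{Kl}.

\begin{thm*}[Klartag]
Let $\beta$ be a bounded function on $T$ with $\int\beta=0$, and let $\varphi$ maximize
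$\int\beta\varphi$ among $\lambda$-Lipschitz functions. Then there is a family of disjoint open
geodesic segments, along which $\varphi$ increases at rate $\lambda$, such that $\beta=0$ almost
everywhere outside their union. The Haar measure on this union disintegrates into measures with
positive log-concave densities $\varrho$ on the segments. On almost every segment $(t_-,t_+)$,
\[
\int_{t_-}^{t_+}\beta\varrho=0\qquad\text{and}\qquad
\int_t^{t_+}\beta\varrho\ge0\quad\forall t\in(t_-,t_+).
\]
\end{thm*}

The last inequality expresses that an optimal transport from $\beta_+$ to $\beta_-$ moves mass along
the segments in the direction of decreasing $\varphi$.

\begin{proof}[Proof of Lemma \ref{lem:trunc}]
Suppose first that $U$ is smooth. Put $\lambda=4L$, and let $\varphi$ minimize $\norm{U-\varphi}_1$
among $\lambda$-Lipschitz functions. Write $q=U-\varphi$. By the Hahn--Banach theorem there is
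$\beta$ with $|\beta|\le1$ and $\beta=\operatorname{sign}q$ on $\{q\ne0\}$, such that $\varphi$
maximizes $\int\beta\varphi$ in the same class. Constants may be added to $\varphi$, so
$\int\beta=0$.

Fix a segment as in the theorem, and put $m(t)=\int_{t_-}^t\varrho$. Let $(t_1,t_2)$ be a component
of $\{q>0\}$ in this segment. Since $\int_{t_-}^{t_2}\beta\varrho\le0$, we have
$m(t_2)\le2m(t_1)$. In particular $t_1>t_-$, and so $q(t_1)=0$. The function $m$ is log-concave, so
$\varrho/m$ is non-increasing. Hence $\varrho\le2\varrho(t_1)$ on $(t_1,t_2)$.

It follows that $w=\min(\varrho,\varrho(t_1))$ satisfies $\varrho/2\le w\le\varrho$ on $(t_1,t_2)$.
It is non-increasing there, being log-concave and maximal at $t_1$. It is thus a mixture of
indicators of intervals $(t_1,t)$, and since $q(t)\ge q(t_1)$ we get $\int_{t_1}^{t_2}q'w\ge0$. As
$q'=U'-\lambda$, this implies
\[
\lambda\int_{t_1}^{t_2}\varrho\le2\int_{t_1}^{t_2}|\nabla U|\,\varrho .
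\]
Reversing signs and orientation gives the same estimate on components of $\{q<0\}$. Summing over
components and integrating over the segments,
\[
4L\,|\{q\ne0\}|\le2\int_{\{q\ne0\}}|\nabla U|\le2\mathcal E+2L\,|\{q\ne0\}|,
\]
which is the first assertion.

For general $U$, apply this to the functions $H_{1/k}U$, for which $\mathcal E$ is no larger. The
resulting functions $\varphi_k$ are equi-Lipschitz and bounded in $L_1$. Pass to a subsequence along
which they converge uniformly and $H_{1/k}U\to U$ almost everywhere, and use Fatou's lemma. The last
assertion follows from the first, since $\nabla U=\nabla\varphi$ almost everywhere on
$\{U=\varphi\}$.
\end{proof}

\end{document}
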